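\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{natbib}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Limiting laws for the critical window of two-neighbour bootstrap percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two-neighbour bootstrap percolation on the grid $[n]^d$ is the standard model of a transition that is set off by one rare nucleus. Its critical probability $p_c$ is known to first order in every dimension. Much less is known about the window around $p_c$ in which the transition takes place: in the plane its width has been bounded by $O(\log\log n/\log^2 n)$, and its shape has not been identified. We determine the width and the shape for every $d\ge2$. At density $p_c\{1+(d-1)y/(d\log n)\}$, the probability of percolation converges to $1-2^{-e^y}$, with an explicit rate that is uniform in $y$. In the plane, the window between the levels $\varepsilon$ and $1-\varepsilon$ therefore has asymptotic width $\frac{\pi^2}{36\log^2n}\log\frac{\log\varepsilon}{\log(1-\varepsilon)}$. The proof treats a sum, the number of infected sites, jointly with an extreme event, the appearance of a nucleus. Over the whole grid the two are asymptotically independent. Near the nucleus the sum is shifted by an essentially deterministic amount, and the reciprocal of this shift is the relative width of the window. We also obtain the asymptotic variance of the threshold and the limiting law of the hitting time.
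\end{abstract}

\section{Introduction}

Many transitions in physics begin with a single rare nucleus, which grows until it has taken over the system. Bootstrap percolation, introduced by \cite{clr}, is the simplest lattice model of this mechanism. It is also a basic tool for more complicated dynamics. \cite{fss} used it to prove fixation in the zero-temperature Ising model, and \cite{hmt} built on it to find the sharp time scale of the Fredrickson--Andersen model of a glass.

Fix $d\ge2$ and infect each site of $[n]^d=\{1,\ldots,n\}^d$ independently with probability $p$. A healthy site becomes infected once it has at least two infected neighbours, and no site recovers. We say that percolation occurs if the whole grid is eventually infected, and we write $P_n(p)$ for the probability of this event. Let $p_\alpha$ solve $P_n(p_\alpha)=\alpha$, and let $p_c=p_{1/2}$. This paper addresses the following question:
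$$
\text{How wide is the window }[p_\varepsilon,p_{1-\varepsilon}],\text{ and what is the limiting shape of }P_n\text{ inside it?}
$$

The rigorous study of $P_n$ goes back to \cite{al}. They showed that $p_c$ has order $(\log n)^{-(d-1)}$ and that percolation is decided by the presence of a critical droplet. Later work falls into two groups.

\begin{itemize}
\item The location of the transition. \cite{holroyd} proved that $p_c\sim\pi^2/(18\log n)$ in the plane. \cite{bbm} and \cite{bbdm} extended this to all dimensions: $p_c\sim(\lambda/\log n)^{d-1}$, with the constant $\lambda$ recalled in Section 2. After the work of \cite{gh} and \cite{ghm}, it was shown by \cite{hm} that
\begin{equation}\label{second}
p_c=\frac{\pi^2}{18\log n}-\frac{\Theta(1)}{(\log n)^{3/2}}\qquad(d=2).
\end{equation}
\cite{uzzell} gave an upper bound of the same type in higher dimensions, and \cite{ht} compared the planar model very precisely with its local version.

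\item The width of the transition. Using the general theorem of \cite{fk}, \cite{bb} proved that
\begin{equation}\label{bbwindow}
p_{1-\varepsilon}-p_\varepsilon=O\Big(\frac{\log\log n}{(\log n)^2}\Big)\qquad(d=2).
\end{equation}
\cite{gh} fixed $p$ and varied $n$ instead, and showed that the transition then takes place while $n$ changes by a bounded factor. This suggests that the factor $\log\log n$ in (\ref{bbwindow}) is superfluous.
\end{itemize}
The general problem of finding the scaling limit of a monotone event inside its threshold window was studied by \cite{as}. To our knowledge, neither the exact order of the window in $p$ nor a limiting profile has been established for bootstrap percolation on $[n]^d$ in any dimension $d\ge2$.

The difficulty is that a window in $n$ can be converted into a window in $p$ only if one knows how the probability of a critical droplet responds to a very small change of $p$. The available estimates are far too coarse for this. Even in the plane, the uncertainty in (\ref{second}) exceeds the window by a factor $\sqrt{\log n}$.

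Our approach has a parallel in a paper on high-dimensional testing. \cite{lixue} proved that the sum of squares and the maximum of the off-diagonal entries of a sample covariance matrix are asymptotically independent. They observed that an exceedance involves only a few columns of the data, and that once these columns are deleted the rest of the sum is independent of it. Following \cite{lls}, they also compared the maximum with an intermediate law, in which the exceedance probability is not replaced by its asymptotic expansion. We take the number of infected sites as the sum and the first critical droplet as the extreme, and adapt their deletion argument in Theorem \ref{joint}. The sum is relevant to the window because the likelihood ratio between two densities is a function of it. Given a droplet in a small cube, the sites outside the cube keep their original law and drop out of the expected likelihood ratio. The response of the droplet probability to $p$ is thus determined by the conditional law of the sum inside the cube, which we find in Theorem \ref{local}. This yields, in Theorem \ref{gumbel},
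$$
P_n\Big(p_c\Big\{1+\frac{(d-1)y}{d\log n}\Big\}\Big)\longrightarrow 1-2^{-e^y}\qquad\text{uniformly in }y,
$$
for every $d\ge2$. In particular, the factor $\log\log n$ in (\ref{bbwindow}) can be removed, the resulting order is exact, and the constant is explicit.

Sections 2 and 3 state the joint laws of the sum and the droplet, first in one cube and then on the whole grid. Section 4 applies them to the window, the moments of the threshold and the hitting time. Section 5 discusses what remains open, and Section 6 contains all proofs.

\section{Local Joint Law}

We begin with notation. Let $\xi_v$, $v\in\Z^d$, be independent uniform variables on $[0,1]$, and let $\omega_p=\{v:\xi_v\le p\}$ be the initially infected set at density $p$. For a finite set $X\subset\Z^d$, its closure $\langle X\rangle$ is the set of sites that are eventually infected when the process starts from $X$. A box is a product of $d$ finite intervals of integers, and $a_j(R)$ is the number of sites along the $j$-th side of the box $R$. We call $R$ \emph{filled} if $\langle\omega_p\cap R\rangle=R$. Percolation is the event that $[n]^d$ is filled.

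Following \cite{holroyd}, define
$$
\beta(u)=\frac{u+\sqrt{u(4-3u)}}{2},\qquad g(z)=-\log\beta(1-e^{-z}),\qquad \lambda=\int_0^\infty g(s^{d-1})\,ds .
$$
For $d=2$ one has $\lambda=\pi^2/18$. The natural length scale at density $p$ is
$$
\ell(p)=q^{-1/(d-1)},\qquad\text{where } q=-\log(1-p).
$$
We fix the exponents and scales
$$
\kappa=\frac1{8d},\quad \gamma=\frac{\kappa}{d},\quad \delta=\frac{\gamma}{4d},\qquad
\ell_n=\frac{\log n}{\lambda},\quad L=\lceil\ell_n(\log\ell_n)^3\rceil,\quad m=\lceil\ell_n^{1+\delta}\rceil,
$$
and let $\cP=\{p:\ell_n/2\le\ell(p)\le2\ell_n\}$. Throughout, $n$ is sufficiently large. The positive constants $c$ and $C$, and those implicit in $O(\cdot)$, depend only on $d$.

A box is \emph{critical} if its longest side lies in $[L,2L]$. For a cube $Q$, let $A(Q)$ be the event that $Q$ contains a filled critical box. The rare event and the sum that we study are
$$
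A=A([m]^d)\qquad\text{and}\qquad N=|\omega_p\cap[m]^d|,
$$
and we write $\rho(p)=P(A)$. The first lemma estimates $\rho$ on the exponential scale.

\begin{lemma}\label{rate}
For every $p\in\cP$,
$$
\big|\log\rho(p)+d\lambda\,\ell(p)\big|\le\ell(p)^{1-\gamma}.
$$
\end{lemma}

\textbf{Remark 1}: With error $o(\ell(p))$, Lemma \ref{rate} is the core of the sharp threshold theorems of \cite{holroyd}, \cite{bbm} and \cite{bbdm}. For $d=2$, sharper estimates are in \cite{ghm} and \cite{hm}. We need a quantitative error in all dimensions, so we give a full proof. It uses Holroyd's decomposition into growth steps and mergers, and the variational principle of these papers. The sum over hierarchies is replaced by an induction against an explicit potential, which makes the error easy to follow.

\smallskip
We can now describe the sum given the rare event. Put
$$
\mu(p)=\frac{d\lambda}{d-1}\,\ell(p),\qquad p^{(\theta)}=\frac{pe^\theta}{1-p+pe^\theta}.
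$$

\begin{theorem}\label{local}
Suppose that $2\ell_n/3\le\ell(p)\le3\ell_n/2$. Then
\begin{equation}\label{shift}
P\Big(\big|N-pm^d-\mu(p)\big|>C\ell_n^{1-\gamma/4}\ \Big|\ A\Big)\le2\exp\big(-\ell_n^{1-3\gamma/4}\big).
\end{equation}
Moreover, uniformly for $|\theta|\le\ell_n^{-\gamma/2}$,
\begin{equation}\label{ratio}
\log\frac{\rho(p^{(\theta)})}{\rho(p)}=\theta\,\mu(p)\big\{1+O(\ell_n^{-\gamma/4})\big\}.
\end{equation}
\end{theorem}

\textbf{Remark 2}: We shall use (\ref{ratio}) with $\theta$ of order $1/\ell_n$. Its left side is then of order one, whereas the error in Lemma \ref{rate} tends to infinity. The gain comes from the convexity of the conditional cumulant generating function of $N$. Recovering a derivative from the values of a convex function is a classical device of statistical mechanics, often called Griffiths' lemma. It works here because the droplet occupies so few sites that the variance of $N$ is only slightly larger than $\log(1/\rho)$. A slight change of density was also used by \cite{sznitman}, to prove deconcentration estimates for Dirichlet eigenvalues among Poissonian obstacles.

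\section{Global Joint Limiting Law}

We now pass to the whole grid. Divide $[m\lfloor n/m\rfloor]^d$ into $k=\lfloor n/m\rfloor^d$ disjoint cubes of side $m$, which we call tiles. Let $I(p)$ be the set of tiles $Q$ for which $A(Q)$ occurs at density $p$, and let
$$
\nu(p)=k\rho(p)=E|I(p)|.
$$
The threshold of the random labels is
$$
p^*=\min\{p:\ \langle\omega_p\cap[n]^d\rangle=[n]^d\},
$$
so that $P(p^*\le p)=P_n(p)$.

\begin{lemma}\label{inter}
For every $p\in\cP$,
\begin{align}
P\big(p^*\le p,\ I(p)=\emptyset\big)&\le C\nu(p)L/m,\label{inter1}\\
P\big(p^*>p,\ I(p)\ne\emptyset\big)&\le\nu(p)e^{-(\log\ell_n)^2}+n^{-1}.\label{inter2}
\end{align}
\end{lemma}

\textbf{Remark 3}: The tiles are independent, so Lemma \ref{inter} says that $P_n(p)$ is close to $1-e^{-\nu(p)}$. This is our intermediate limiting distribution. It is a precise form of the nucleation picture of \cite{al}, which also underlies the window in $n$ found by \cite{gh}. By itself it says nothing about the window in $p$.

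\smallskip
Define
$$
w_n=\frac{d\log n}{d-1},\qquad Y_n=w_n\Big(\frac{p^*}{p_c}-1\Big),\qquad F(y)=1-2^{-e^y}.
$$
Here $F$ is the Gumbel law for minima, shifted to have median zero. Theorem \ref{local} turns the intermediate distribution into the final one.

\begin{theorem}\label{gumbel}
For every $d\ge2$,
\begin{equation}\label{main}
\sup_y\big|P(Y_n\le y)-F(y)\big|\le C(\log n)^{-1/(64d^3)},
\end{equation}
and
\begin{equation}\label{centre}
p_c=\Big(\frac{\lambda}{\log n}\Big)^{d-1}\Big\{1+O\big((\log n)^{-1/(8d^2)}\big)\Big\}.
\end{equation}
\end{theorem}

\textbf{Remark 4}: For $d=2$, (\ref{centre}) is weaker than (\ref{second}). For $d\ge3$, we know of no earlier lower bound on $p_c$ whose relative error is a negative power of $\log n$. We have not tried to optimize either exponent.

\smallskip
The shift (\ref{shift}) is invisible in the total number of infected sites. Let
$$
S_n=\frac{|\omega_{p_c}\cap[n]^d|-n^dp_c}{\sqrt{n^dp_c(1-p_c)}},
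$$
and let $\Phi$ be the standard normal distribution function. The following is the counterpart for this model of the joint law of \cite{lixue}.

\begin{theorem}\label{joint}
For every $d\ge2$,
$$
\sup_{u,y}\big|P(S_n\le u,\ Y_n\le y)-\Phi(u)F(y)\big|\le C(\log n)^{-1/(64d^3)}.
$$
\end{theorem}

\section{The Critical Window}

The limiting law answers the question in the introduction. The unit in which the window is measured is
$$
\Delta_n=\frac{(d-1)\lambda^{d-1}}{d\,(\log n)^d},
$$
which equals $\pi^2/(36\log^2n)$ in the plane.

\begin{theorem}\label{window}
Fix $d\ge2$ and $0<\varepsilon<1/2$. As $n\to\infty$,
$$
p_{1-\varepsilon}-p_\varepsilon\sim\Delta_n\log\frac{\log\varepsilon}{\log(1-\varepsilon)}.
$$
All moments of $Y_n$ converge to those of $F$. In particular, with $\gamma_E$ denoting Euler's constant,
$$
Ep^*=p_c-\{\gamma_E+\log\log2+o(1)\}\Delta_n,\qquad \operatorname{Var}(p^*)\sim\frac{\pi^2}{6}\Delta_n^2 .
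$$
\end{theorem}

Next, infect the sites of $[n]^d$ one at a time in uniformly random order, and let $\tau_n$ be the first time at which the chosen sites percolate. Then $P(\tau_n\le M)$ is the proportion of $M$-element subsets of the grid that percolate.

\begin{coro}\label{hitting}
For every $d\ge2$, the variable $(\tau_n-n^dp_c)/(n^d\Delta_n)$ converges to $F$ in distribution and with all moments.
\end{coro}

\section{Discussion}

We have found the width and the profile of the critical window for the two-neighbour rule in every dimension. The centring $p_c$ is the median of the threshold. An explicit formula for $p_c$ to the accuracy $\Delta_n$ is a separate and much finer problem, as (\ref{second}) shows, and we do not solve it.

The proof of Theorem \ref{local} uses nothing about the event $A$ except Lemma \ref{rate} and the size of the cube. It should therefore apply to other nucleation models in which the expected number of infected sites in a droplet is comparable with the cost of the droplet. It does not cover the $r$-neighbour rule with $r\ge3$, where the first quantity is much larger than the second. The window for those rules remains open.

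\section{Proofs}

We first collect the standard tools. A slice of a box $R$ in direction $j$ is the set of sites of $R$ with a given $j$-th coordinate. It is occupied if it meets $\omega_p$, and vacant otherwise. Distances are graph distances in $\Z^d$. The next lemma is the rectangles process; see \cite{al}, \cite{holroyd} and \cite{bbm}.

\begin{lemma}\label{merge}
(a) The closure of a finite connected set, or of a union of two boxes at distance at most $2$, is its bounding box. A union of boxes at pairwise distances at least $3$ equals its own closure.

(b) If $R$ is filled, there is a binary tree of boxes with root $R$ whose leaves are the sites of $\omega_p\cap R$. Each node is the closure of the leaves below it. Each internal node $R'$ is the bounding box of its children $R_1$ and $R_2$, and
$$
a_j(R')+1\le\{a_j(R_1)+1\}+\{a_j(R_2)+1\}\qquad(1\le j\le d).
$$
\end{lemma}

Part (b) follows from (a) by starting with single sites and merging two boxes at distance at most $2$ for as long as possible. Every node is filled, and two siblings are filled by disjoint sets of infected sites. By the inequality of \cite{bk}, the probability that two given boxes are filled by disjoint sets is at most the product of the two probabilities. Part (a) also shows that if $X\subset R$ misses an end slice of $R$, or two consecutive slices, then $\langle X\rangle\ne R$.

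The second tool is from \cite{holroyd}.

\begin{lemma}\label{gaps}
(a) Consider $t\ge0$ independent slices in a row, each occupied with probability $1-e^{-z}$. The probability that no two consecutive slices are vacant lies between $e^{-tg(z)}$ and $e^{-(t-1)g(z)}$.

(b) The function $g$ is smooth, positive, decreasing and convex on $(0,\infty)$. It satisfies $g(z)\le\frac12\log(1/z)+C$ for $z\le1$, and $ce^{-2z}\le g(z)\le Ce^{-2z}$ for $z\ge1$.
\end{lemma}

Indeed, with $u=1-e^{-z}$ the probabilities in (a) obey $b_t=ub_{t-1}+u(1-u)b_{t-2}$ and $b_0=b_1=1$, and $\beta(u)$ is the positive root of this recursion. Convexity holds because $\beta$ is increasing and concave on $[0,1]$.

\subsection{Proof of Lemma \ref{rate}}

In this subsection $\ell=\ell(p)$, so that $q=\ell^{-(d-1)}$ and $q/2\le p\le q$.

\begin{proof}[Proof of the lower bound]
Let $t=\lceil\sqrt\ell\,\rceil$ and $J=\lceil L/t\rceil$. The cube $[Jt]^d$ is critical and lies in $[m]^d$. We give a sufficient condition for it to be filled.

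First require that the $d$ edges of $[t]^d$ through $(1,\ldots,1)$ are infected. This fills $[t]^d$ and has probability at least $p^{dt}$. For $1\le i<J$ and $1\le j\le d$, consider the arm of sites whose $j$-th coordinate lies in $(it,(i+1)t]$ and whose other coordinates lie in $[it]$. It consists of $t$ slices with $(it)^{d-1}$ sites each. Require that the last slice is occupied and that no two consecutive slices are vacant. By Lemma \ref{gaps} and the inequality of \cite{harris}, this has probability at least $p\exp\{-tg((it/\ell)^{d-1})\}$.

By Lemma \ref{merge}(a), if $[it]^d$ is infected then so are its $d$ arms, and hence so is $[(i+1)t]^d$. The arms are disjoint and $g$ is decreasing, so
$$
\rho(p)\ge p^{d(t+J)}\exp\Big\{-d\sum_{i\ge1}tg\big((it/\ell)^{d-1}\big)\Big\}\ge p^{d(t+J)}e^{-d\lambda\ell}.
$$
Since $d(t+J)\log(1/p)=O(\ell^{1/2}\log^4\ell)$, the lower bound follows.
\end{proof}

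\begin{proof}[Proof of the upper bound]
Put
$$
T=\ell^{1/3},\qquad Z=\kappa\log\ell,\qquad \eta=\ell^{-\kappa},\qquad h(z)=g(z+\eta).
$$
The function $h$ is smooth, positive, decreasing and convex on $[0,\infty)$. By Lemma \ref{gaps}(b),
\begin{equation}\label{hbounds}
e^{h(0)}\le C\ell^{\kappa/2},\qquad c\ell^{-2\kappa}\le h(Z)\le C\ell^{-2\kappa}.
\end{equation}
For $x\in(0,\infty)^d$ let $z_j(x)=\prod_{i\ne j}x_i$. For a box $R$ let
$$
x_j(R)=\frac{a_j(R)+1}{\ell},\qquad \phi(R)=\sum_{j=1}^d\{a_j(R)+1\}.
$$
Let $\cC$ be the class of boxes with $x_j(R)\le Z$ and $z_j(x(R))\le Z$ for all $j$. It contains the single sites, and it contains every sub-box of each of its members. The proof has four steps.

\smallskip
\emph{Step 1: a potential.} Define
$$
W(x)=\sum_{j=1}^d\int_0^{x_j}h\Big(\prod_{i\ne j}\min(x_i,s)\Big)\,ds,\qquad W(R)=W(x(R)).
$$
We claim that
\begin{equation}\label{calib}
\partial_rW(x)\le h(z_r(x))\qquad(1\le r\le d).
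\end{equation}
For $j\ne r$ write $\Pi_j(s)=\prod_{i\ne j,r}\min(x_i,s)$, and let $f(s)=h(\prod_{i\ne r}\min(x_i,s))$. Differentiation gives
$$
\partial_rW(x)=f(x_r)+\sum_{j:\,x_j>x_r}\int_{x_r}^{x_j}h'\big(x_r\Pi_j(s)\big)\Pi_j(s)\,ds,
$$
which is continuous in $x$. On the other hand,
$$
h(z_r(x))=f(x_r)+\int_{x_r}^\infty f'(s)\,ds=f(x_r)+\sum_{j:\,x_j>x_r}\int_{x_r}^{x_j}h'\big(s\Pi_j(s)\big)\Pi_j(s)\,ds .
$$
Since $h'$ is increasing, (\ref{calib}) follows.

We draw two consequences. For boxes $R'\subset R$ put $t_j=a_j(R)-a_j(R')$ and
$$
U(R',R)=\sum_{j=1}^dt_j\,h\big(z_j(x(R'))\big).
$$
Integrating (\ref{calib}) along the segment from $x(R')$ to $x(R)$, on which each $z_j$ increases, gives
\begin{equation}\label{grow}
\ell\{W(R)-W(R')\}\le U(R',R).
\end{equation}

Next, suppose that $\max(x_i,x_i')\le x_i''\le x_i+x_i'$ for all $i$. Join $x$ to $x''$ by the path whose $i$-th coordinate at time $s\ge0$ is $\min(x_i+s,x_i'')$. This coordinate is at least $\min(x_i',s)$, and it moves only while $s<x_i'$. Hence (\ref{calib}) gives $W(x'')-W(x)\le W(x')$. If $R'$ is the bounding box of two boxes $R_1,R_2$ at distance at most $2$, we conclude that
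\begin{equation}\label{subadd}
W(R')\le W(R_1)+W(R_2).
\end{equation}

\emph{Step 2: the cost of a short growth step.} Let $R'\subset R\in\cC$ with $\phi(R)-\phi(R')\le2T$. Let $D(R',R)$ be the event that $\langle R'\cup(\omega_p\cap R)\rangle=R$. It depends only on the sites of $R\setminus R'$, and it occurs whenever $R$ is filled. We claim that
\begin{equation}\label{cross}
P\big(D(R',R)\big)\le\ell\,e^{-U(R',R)}.
\end{equation}
In direction $j$, the slices of $R$ that miss $R'$ form at most two runs, of total length $t_j$. On $D(R',R)$, no two consecutive slices of a run are vacant.

Call a site of $R$ a corner site if at least two of its coordinates lie outside the corresponding ranges of $R'$. There are at most $CT^2(Z\ell)^{d-2}$ corner sites. Every other site of $R\setminus R'$ belongs to exactly one of the slices just described. Such a slice in direction $j$ has $\prod_{i\ne j}a_i(R')$ non-corner sites. The non-corner parts are therefore occupied independently, with probabilities at most $1-\exp\{-z_j(x(R'))-\eta\}$.

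Condition on the corner sites, and let $K$ be the number of infected ones. In direction $j$, discard the slices that contain an infected corner site. At most $K+2$ runs remain, of total length at least $t_j-K$. By Lemma \ref{gaps}(a), the conditional probability of $D(R',R)$ is at most
$$
\prod_{j=1}^d\exp\big\{-(t_j-2K-2)\,h(z_j(x(R')))\big\}\le e^{-U(R',R)}(C\ell^{\kappa})^{d(K+1)},
$$
where we used (\ref{hbounds}). The variable $K$ is binomial with mean at most $CZ^{d-2}\ell^{-1/3}$, and $d\kappa=1/8$. Hence
$$
E(C\ell^\kappa)^{dK}\le\exp\{CZ^{d-2}\ell^{-1/3+1/8}\}\le2,
$$
and (\ref{cross}) follows.

\smallskip
\emph{Step 3: an induction.} Let $B=(6d+2)\log\ell$. We prove by induction on $\phi(R)$ that, for all $R\in\cC$,
\begin{equation}\label{induct}
P(R\text{ is filled})\le\exp\big\{-(1-\eta)\ell W(R)-B\,\mathbf 1_{\{\phi(R)>T\}}\big\}.
\end{equation}

Suppose first that $\phi(R)\le3T$, and let $a$ be the longest side of $R$, so that $\phi(R)\le2da$. Each of the $a$ slices in that direction is occupied with probability at most $q(3T)^{d-1}\le3\ell^{-2/3}$. If $R$ is filled, both end slices are occupied and no two consecutive slices are vacant, so at least $a/2$ slices are occupied. Thus
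$$
P(R\text{ is filled})\le2^a(3\ell^{-2/3})^{a/2}\le\ell^{-a/4}\le\ell^{-\kappa\phi(R)}.
$$
Also $\ell W(R)\le\phi(R)h(0)\le\frac34\kappa\phi(R)\log\ell$. Since $\frac14\kappa T\log\ell\ge B$, this proves (\ref{induct}) for such $R$.

Now suppose that $\phi(R)>3T$ and that $R$ is filled. In the tree of Lemma \ref{merge}, descend from the root, always moving to a child with the larger value of $\phi$. Let $R_1$ be the first node on this path with $\phi(R)-\phi(R_1)\ge T$. Let $R'$ be its parent and $R_2$ its sibling, so that $\phi(R)-\phi(R')<T$. One of the following holds.
\begin{itemize}
\item[(i)] $\phi(R)-\phi(R_1)\le2T$. Then $\phi(R_1)>T$, the box $R_1$ is filled, and $D(R_1,R)$ occurs.
\item[(ii)] $\phi(R)-\phi(R_1)>2T$. Then $\phi(R_1)\ge\phi(R_2)\ge\phi(R')-\phi(R_1)>T$, the boxes $R_1$ and $R_2$ are filled by disjoint sets, and $D(R',R)$ occurs.
\end{itemize}
The induction hypothesis applies to $R_1$ and $R_2$. In each case the event $D$ is independent of the other events listed, and $R$ has at most $\ell^{3d}$ sub-boxes.

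In case (i), $\sum_jt_j\ge T$, so (\ref{hbounds}) gives $\eta U(R_1,R)\ge c\ell^{1/3-3\kappa}$. By (\ref{grow}) and (\ref{cross}), this case has probability at most
$$
\ell^{3d+1}\exp\big\{-(1-\eta)\ell W(R)-B-c\ell^{1/3-3\kappa}\big\}.
$$
By the van den Berg--Kesten inequality, (\ref{grow}), (\ref{subadd}) and (\ref{cross}), case (ii) has probability at most
$$
\ell^{6d+1}\exp\big\{-(1-\eta)\ell W(R)-2B\big\}.
$$
Since $3\kappa<1/3$ and $e^{-B}=\ell^{-6d-2}$, each bound is at most half of the right side of (\ref{induct}). This completes the induction.

\smallskip
\emph{Step 4: leaving the class $\cC$.} A critical box is not in $\cC$. So on $A$, the tree of a filled critical box has a node $R\notin\cC$ whose children $R_1,R_2$ are both in $\cC$. We claim that every such $R$ satisfies
\begin{equation}\label{terminal}
W(R)\ge d\lambda-C\ell^{-\kappa/(d-1)}\log\ell .
\end{equation}
Write $x=x(R)$ and order its coordinates so that $x_1\le\cdots\le x_d\le2Z$. Then $z_1(x)$ is the largest of the $z_j(x)$, and either $z_1(x)>Z$ or $x_d>Z$.

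If $x_d>Z$ and $z_d(x)\le1$, the term $j=d$ of $W$ gives $W(x)\ge Zh(1)\ge d\lambda$. If $x_d>Z$ and $z_d(x)>1$, then $\prod_{1<i<d}x_i\ge1$, and so $z_1(x)>Z$. It remains to treat the case $z_1(x)>Z$.

Raise $x_1,x_2,\ldots,x_{d-1}$ to the value $x_d$, one after another. While coordinate $j$ is being raised, $z_j$ equals $x_d^{j-1}\prod_{i>j}x_i\ge z_1(x)>Z$. By (\ref{calib}),
$$
W(x)\ge W(x_d,\ldots,x_d)-2dZh(Z)=d\int_0^{x_d}h(s^{d-1})\,ds-2dZh(Z).
$$
Since $x_d^{d-1}>Z$, extending the integral to infinity changes it by at most $\int_Z^\infty g\le C\ell^{-2\kappa}$. With $b=\eta^{1/(d-1)}$ we have $s^{d-1}+\eta\le(s+b)^{d-1}$, and therefore
$$
\int_0^\infty h(s^{d-1})\,ds\ge\int_b^\infty g(s^{d-1})\,ds\ge\lambda-Cb\log\ell .
$$
Together with (\ref{hbounds}), this proves (\ref{terminal}).

There are at most $m^{4d}$ choices for $(R_1,R_2)$. The van den Berg--Kesten inequality, (\ref{induct}), (\ref{subadd}) and (\ref{terminal}) now give
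$$
\rho(p)\le m^{4d}\exp\big\{-(1-\eta)\ell\big(d\lambda-C\ell^{-\kappa/(d-1)}\log\ell\big)\big\}\le\exp\{-d\lambda\ell+\ell^{1-\gamma}\},
$$
because $\gamma<\kappa/(d-1)\le\kappa$.
\end{proof}

From here on we write $\ell=\ell_n$.

\subsection{Proof of Theorem \ref{local}}

\begin{proof}
Let $V=m^d$ and $\mu=\mu(p)$, and note that $pV\le C\ell^{1+d\delta}=C\ell^{1+\gamma/4}$. Define
$$
\psi(\theta)=\log E\big[e^{\theta(N-pV-\mu)}\,\big|\,A\big].
$$
This function is convex and $\psi(0)=0$. The event $A$ depends only on the $V$ sites of the cube. Summing over their configurations gives
$$
E[e^{\theta N}\mathbf 1_A]=(1-p+pe^\theta)^V\rho(p^{(\theta)}).
$$
For $|\theta|\le1$ we have $V\log(1-p+pe^\theta)=\theta pV+O(\theta^2pV)$, and hence
\begin{equation}\label{tilt}
\psi(\theta)=\log\frac{\rho(p^{(\theta)})}{\rho(p)}-\theta\mu+O(\theta^2\ell^{1+\gamma/4}).
\end{equation}

Let $\theta_0=\ell^{-\gamma/2}$ and $|\theta|\le\theta_0$. Put $q_\theta=-\log(1-p^{(\theta)})$. The derivative of $\log q_\theta$ in $\theta$ is $p^{(\theta)}/q_\theta=1+O(p)$, and $p=O(1/\ell)$. It follows that $p^{(\theta)}\in\cP$ and
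$$
d\lambda\{\ell(p)-\ell(p^{(\theta)})\}=\theta\mu+O(\theta^2\ell+|\theta|).
$$
Insert Lemma \ref{rate} into (\ref{tilt}) at the two points $\pm\theta_0$. This gives
\begin{equation}\label{ends}
|\psi(\pm\theta_0)|\le C\ell^{1-3\gamma/4}=C\theta_0\ell^{1-\gamma/4}.
\end{equation}
The bound (\ref{shift}) follows from (\ref{ends}) and the exponential Markov inequality.

By convexity, (\ref{ends}) implies $\psi(\theta)\le C|\theta|\ell^{1-\gamma/4}$ for all $|\theta|\le\theta_0$. Convexity also gives $\psi(\theta)\ge-\psi(-\theta)$, so
$$
|\psi(\theta)|\le C|\theta|\ell^{1-\gamma/4}\qquad(|\theta|\le\theta_0).
$$
The error term in (\ref{tilt}) obeys the same bound on this interval. Since $\mu\ge c\ell$, we obtain (\ref{ratio}).
\end{proof}

\subsection{Proof of Lemma \ref{inter}}

\begin{proof}
We first prove (\ref{inter1}). Suppose that $[n]^d$ is filled. In its tree, take a node with longest side at least $L$ whose children have longest sides less than $L$. This node is a filled critical box. If $I(p)=\emptyset$, it is not contained in any tile.

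Every critical box lies in a cube of the form $[4L]^d+2Lv$ with $v\in\Z^d$. A critical box in $[n]^d$ that is not contained in a tile either crosses a hyperplane between tiles or meets the untiled margin, whose thickness is less than $m$. The number of cubes needed to contain all such boxes is therefore at most
$$
C\Big(\frac nm+\frac mL\Big)\Big(\frac nL\Big)^{d-1}\le C\Big(\frac nL\Big)^d\frac Lm .
$$
Let $\rho_0=P(A([4L]^d))$. A tile contains $M=\lfloor m/(4L)\rfloor^d$ disjoint cubes of side $4L$, so $\rho(p)\ge1-e^{-M\rho_0}\ge\frac12\min(1,M\rho_0)$. Lemma \ref{rate} shows that $\rho(p)<1/2$, and thus $\rho_0\le C(L/m)^d\rho(p)$. A union bound now gives (\ref{inter1}).

We turn to (\ref{inter2}). Let $R$ be a critical box inside a tile, with sides $a_1\le\cdots\le a_d$. Call $R$ thin if $qa_1\cdots a_{d-1}\le1$. By Lemma \ref{gaps}(a), a thin box is filled with probability at most $e^{-(L-1)g(1)}$. There are at most $n^dm^d$ boxes inside tiles, and $L/\log n\to\infty$. So the probability that some thin one is filled is at most $1/n$.

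If $R$ is not thin, then $\prod_{i<d}\{a_i/\ell(p)\}>1$, and hence $\prod_{1<i<d}\{a_i/\ell(p)\}\ge1$. Therefore
$$
qa_2\cdots a_d\ge a_d/\ell(p)\ge\tfrac12(\log\ell)^3 .
$$
Choose a deterministic sequence of boxes from $R$ to $[n]^d$, in which each step adds one slice and lengthens a shortest side by one. By Lemma \ref{merge}(a), percolation occurs if $R$ is filled and all added slices are occupied. A slice that is added when the shortest side equals $s$ has at least $\max(a_2\cdots a_d,\,s^{d-1})$ sites, and each value of $s$ occurs in at most $d$ steps. The probability that some added slice is vacant is thus at most
$$
d\sum_{s\ge1}\exp\big\{-\tfrac14(\log\ell)^3-\tfrac12qs^{d-1}\big\}\le C\ell\,e^{-(\log\ell)^3/4}.
$$
The added slices are disjoint from $R$, so this event is independent of the event that $R$ is filled. The latter has probability at most $\rho(p)$. Summing over the at most $km^{2d}$ choices of $R$ gives (\ref{inter2}).
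\end{proof}

\subsection{Proof of Theorem \ref{gumbel}}

\begin{proof}
By Lemma \ref{rate}, for $p\in\cP$ we have $\rho(p)\le n^{-1/2}$ and
\begin{equation}\label{lognu}
\log\nu(p)=d\log n-d\lambda\ell(p)+O(\ell^{1-\gamma}).
\end{equation}
Independence of the tiles gives $P(I(p)=\emptyset)=(1-\rho(p))^k=e^{-\nu(p)}+O(\nu(p)\rho(p))$. Since $L/m\le\ell^{-3\delta/4}$, Lemma \ref{inter} yields
\begin{equation}\label{interlaw}
\big|P_n(p)-1+e^{-\nu(p)}\big|\le C\{1+\nu(p)\}\ell^{-3\delta/4}\qquad(p\in\cP).
\end{equation}

The function $\nu$ is continuous and increasing. By (\ref{lognu}) it tends to $0$ at the left end of $\cP$ and to $\infty$ at the right end. By (\ref{interlaw}), $p_c$ lies between the points at which $\nu=1/4$ and $\nu=2$. Applying (\ref{interlaw}) and (\ref{lognu}) at $p_c$, we find
\begin{equation}\label{atpc}
\nu(p_c)=\log2+O(\ell^{-3\delta/4}),\qquad \lambda\ell(p_c)=\{1+O(\ell^{-\gamma})\}\log n .
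\end{equation}
The second relation gives (\ref{centre}), and it also shows that $\mu(p_c)=w_n\{1+O(\ell^{-\gamma})\}$.

Let $p(y)=p_c(1+y/w_n)$ and $y_0=\ell^{\gamma/8}$. For $|y|\le y_0$ we have $p(y)=p_c^{(\theta)}$ with
$$
\theta=\log\Big(1+\frac y{w_n}\Big)+\log\frac{1-p_c}{1-p(y)}=\frac{y}{w_n}\big\{1+O(\ell^{\gamma/8-1})\big\}.
$$
In particular $|\theta|\le\ell^{-\gamma/2}$. Theorem \ref{local} gives $\log\{\nu(p(y))/\nu(p_c)\}=y+O(\ell^{-\gamma/8})$. Since $\gamma/8\ge\delta$, we obtain from (\ref{atpc}) that
\begin{equation}\label{nuy}
\nu(p(y))=e^y\log2\,\big\{1+O(\ell^{-3\delta/4})\big\}\qquad(|y|\le y_0).
\end{equation}

Put $y_1=(\delta/4)\log\ell$. Recall that $P(Y_n\le y)=P_n(p(y))$, and note that $te^{-t}$ is bounded for $t\ge0$. Then (\ref{interlaw}) and (\ref{nuy}) give
$$
|P(Y_n\le y)-F(y)|\le C\ell^{-\delta/2}\qquad(-y_0\le y\le y_1).
$$
Both $F(-y_0)$ and $1-F(y_1)$ are $O(\ell^{-\delta/2})$, so monotonicity extends this bound to all $y$. Finally, $\delta/2=1/(64d^3)$.
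\end{proof}

\subsection{Proof of Theorem \ref{joint}}

\begin{proof}
By monotonicity in $y$ and Theorem \ref{gumbel}, it suffices to consider $-y_0\le y\le y_1$. Write $I=I(p(y))$. By Lemma \ref{inter} and (\ref{nuy}), the events $\{Y_n\le y\}$ and $\{I\ne\emptyset\}$ differ by an event of probability $O(\ell^{-\delta/2})$.

Now delete the labels $\xi_v$ in each tile $Q\in I$. Replace them, independently, by labels conditioned on the failure of $A(Q)$ at density $p(y)$. Given $I$, the new configuration has the same law whatever $I$ is, so it is independent of $I$. Let $S_n'$ be the statistic $S_n$ computed from it. At most $|I|m^d$ labels have changed, so
$$
E|S_n-S_n'|\le\frac{\nu(p(y))\,m^d}{\sqrt{n^dp_c(1-p_c)}}\le n^{-3/4}.
$$
Hence $P(|S_n-S_n'|>n^{-1/2})\le n^{-1/4}$. Using this bound twice, we get
\begin{align*}
P(S_n\le u,\ I\ne\emptyset)&\le P(S_n'\le u+n^{-1/2})P(I\ne\emptyset)+n^{-1/4}\\
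&\le P(S_n\le u+2n^{-1/2})P(I\ne\emptyset)+2n^{-1/4}.
\end{align*}
The corresponding lower bound is obtained in the same way. The Berry--Esseen theorem gives $\sup_u|P(S_n\le u)-\Phi(u)|\le n^{-1/4}$, and Theorem \ref{gumbel} gives $P(I\ne\emptyset)=F(y)+O(\ell^{-\delta/2})$. The result follows.
\end{proof}

\subsection{Proof of Theorem \ref{window}}

\begin{proof}
By (\ref{centre}), $p_c/w_n\sim\Delta_n$. Since $F$ is continuous and strictly increasing, (\ref{main}) implies
$$
p_\alpha=p_c+\Big\{\log\frac{-\log(1-\alpha)}{\log2}+o(1)\Big\}\Delta_n
$$
for each fixed $\alpha\in(0,1)$. This gives the width of the window.

For the moments, note that $|Y_n|\le w_n/p_c\le C\ell^d$ always. For $-y_0\le y\le0$, (\ref{inter1}) and (\ref{nuy}) give
$$
P(Y_n\le y)\le C\nu(p(y))\le Ce^y .
$$
For $0\le y\le\log\ell$, (\ref{inter2}) and (\ref{nuy}) give
$$
P(Y_n>y)\le\exp(-e^y/2)+\ell e^{-(\log\ell)^2}+n^{-1}.
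$$
In particular, the probability that $Y_n$ lies outside $(-y_0,\log\ell\,]$ is smaller than every power of $1/\ell$. Together these bounds show that $\sup_nE|Y_n|^j<\infty$ for every $j$, so all moments converge.

The law $F$ is that of $\log(\mathcal E/\log2)$, where $\mathcal E$ is a standard exponential variable. Its mean is $-\gamma_E-\log\log2$ and its variance is $\pi^2/6$.
\end{proof}

\subsection{Proof of Corollary \ref{hitting}}

\begin{proof}
Infect the sites in increasing order of their labels, so that $\tau_n=|\omega_{p^*}\cap[n]^d|$. The Dvoretzky--Kiefer--Wolfowitz inequality \citep{massart} gives
$$
P\big(|n^{-d}\tau_n-p^*|>n^{-1/2}\big)\le2\exp(-2n^{d-1}).
$$
Both $n^{-d}\tau_n$ and $p^*$ lie in $[0,1]$, and $1/\Delta_n$ is of order $(\log n)^d$. Hence $(n^{-d}\tau_n-p^*)/\Delta_n$ tends to zero in every $L^j$. The corollary now follows from Theorems \ref{gumbel} and \ref{window}.
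\end{proof}

\end{document}
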